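\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\seq{\subseteq}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\crs{\operatorname{cr}}

\title{Stability in a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a complex curve. We prove that every formula $\exists z\,\theta(x,y,z)$, with $\theta$ quantifier-free and $x,z$ single variables, is stable in $K$. This fails with two quantifiers, and it fails in positive characteristic. The underlying result is an unconditional uniform Mordell theorem for fiber products of many covers of the line, with a bound that is independent of heights, bad reduction, and Mordell--Weil rank. As an application, we solve the polynomial analogue of the Erd\H{o}s--Moser problem on sumsets of squares. The main tools are Langer's orbifold Bogomolov--Miyaoka--Yau inequality and the Hodge index theorem.
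\end{abstract}

\maketitle

\section{Introduction}

Local stability theory studies one formula at a time, and asks nothing of the ambient structure. In groups it is very effective. For example, Conant \cite{Con} showed that if the relation $xy\in A$ is stable, then $A$ differs from a union of cosets of a finite-index subgroup by a non-generic set. But for sets of arithmetic origin, deciding whether such a relation is stable can be a hard Diophantine problem. The squares in $(\Z,+)$ are a case in point. A problem going back to Erd\H{o}s and Moser asks whether they contain arbitrarily large sumsets, and a negative answer is known only under the Bombieri--Lang conjecture (see \cite{AABL}, \cite{ShSo}).

Let us fix terminology. A relation $\varphi(x;y)$ is \textbf{$k$-stable} if there are no $a_1,\ldots,a_k$ and $b_1,\ldots,b_k$ such that $\varphi(a_i;b_j)$ holds exactly when $i\leq j$. We call it \textbf{stable} if it is $k$-stable for some $k$. For a formula, this is stability in the complete theory, which is stronger than the stability ``in a model'' studied in \cite{Con}.

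The same issue lies at the center of the Stable Fields Conjecture, which predicts that an infinite field in which all formulas are stable is separably closed. Duret \cite{Dur} proved this for PAC fields, and Johnson, Tran, Walsberg, and Ye \cite{JTWY} for large fields. Very recently, Conant, Freitag, Terry, and Ye \cite{CFTY} settled the case of positive characteristic. Their unstable formula has a single existential quantifier, and says that $(y_1-x)/(y_2-x)$ is an $\ell$-th power. In characteristic $0$, they and independently Dembner and Franklin \cite{DF} showed that the test case $\C(t)$ is unstable. The witness in \cite{CFTY} is a formula in two free variables with \emph{two} existential quantifiers. Our first result says that one quantifier is never enough.

\begin{theorem}\label{thm:stable}
Let $K$ be the function field of a complex curve. Suppose $\theta(x,y,z)$ is a quantifier-free formula in the language of rings, with parameters from $K$, where $x$ and $z$ are single variables and $y$ is any tuple. Then $\varphi(x;y):=\exists z\,\theta(x,y,z)$ is stable in $K$.
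\end{theorem}

So the positive characteristic proof has no counterpart in characteristic $0$, whichever formula of this shape one tries. In the language of \cite{Con}, the set of values of any rational function on any curve over $K$ is a $k$-stable subset of $(K,+)$, for some $k$.

Theorem \ref{thm:stable} comes from a uniform bound on rational points. A \textbf{$d$-cover} is a nonconstant $K$-morphism $\pi\colon C\to\P^1$ of degree at most $d$, where $C$ is a smooth projective geometrically irreducible curve over $K$ of genus at most $d$. The \textbf{values} of $\pi$ are the points of $\pi(C(K))$. Isomorphisms of covers are taken over $\P^1_K$.

\begin{theorem}\label{thm:uniform}
For all $d$ and $g$ there is an integer $N$ with the following property. Let $K$ be the function field of a complex curve of genus $g$, and let $\pi_1,\ldots,\pi_N$ be pairwise non-isomorphic $d$-covers. Then one of the following holds.
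\begin{enumerate}[$(i)$]
\item The covers $\pi_1,\ldots,\pi_N$ have fewer than $N$ common values.
\item There is a complex curve $T$, and a nonconstant $K$-morphism $f\colon T_K\to\P^1$, which factors through every $\pi_j$.
\end{enumerate}
\end{theorem}

In case $(ii)$ the complex points of $T$ give infinitely many common values, so the exception is necessary. It cannot occur if one of the curves is non-isotrivial of genus at least $2$.

Uniform bounds for rational points are predicted by Lang's conjectures, following Caporaso, Harris, and Mazur \cite{CHM}. The unconditional bounds that we know for general curves depend on the places of bad reduction, as in Caporaso \cite{Cap}, or on the Mordell--Weil rank, as in Dimitrov, Gao, and Habegger \cite{DGH}. Neither quantity is bounded in Theorem \ref{thm:uniform}. The simplest case already answers the question of Erd\H{o}s and Moser for polynomials.

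\begin{corollary}\label{cor:EM}
For all $\ell\geq 2$ and $g$ there is an integer $N$ such that the following hold whenever $K$ is the function field of a complex curve of genus $g$.
\begin{enumerate}[$(a)$]
\item If $a_1,\ldots,a_N\in K$ are distinct and do not lie on a complex line $w+u\C$, then there are fewer than $N$ elements $x\in K$ such that every $x+a_j$ is an $\ell$-th power.
\item If $A,B\seq K$ have size at least $N$, and $A+B$ consists of $\ell$-th powers, then $A+B\seq u\C$ for some $u\in K$.
\end{enumerate}
\end{corollary}

We emphasize what is not proved here. We do not decide the Stable Fields Conjecture in characteristic $0$, and we do not obtain a uniform Mordell theorem for arbitrary curves over $K$.

The proof views rational points as sections of a fibered surface, and has three parts. First, many sections of a surface must cross each other at many different points, unless they are constant. This uses Langer's inequality \cite{Lan}, in the spirit of Hirzebruch's work on line arrangements \cite{Hir} and Miyaoka's bounds for curves on surfaces \cite{Miy}. Second, if the sections lift to many covers then, by the Hodge index theorem, their lifts are evenly spread over the sheets of most of these covers. This forces the sections to be tangent to the branch curves very often. Third, an auxiliary polynomial shows that so many tangencies occur only if the sections satisfy a first-order differential equation, which is incompatible with the crossings. The passage to a differential equation follows Bogomolov \cite{Bog}, and its exclusion is a uniform analogue of the Darboux--Jouanolou theorem \cite{Jou}.

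Section \ref{sec:prelim} collects the facts on surfaces that we need, and Section \ref{sec:heights} compares the height of a cover with the heights of its values. Crossings and differential equations are treated in Section \ref{sec:cross}. The main argument is in Section \ref{sec:common}, and the results stated above are deduced in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Curves and covers}

Throughout, $K=\C(\Gamma)$ where $\Gamma$ is a smooth projective complex curve of genus $g$. Implied constants, and thresholds described as ``large'', depend only on $d$ and $g$ unless we indicate otherwise.

Curves over $K$ are smooth, projective, and geometrically irreducible, and a \textbf{cover} is a nonconstant $K$-morphism of curves. A curve is \textbf{constant} if it can be identified with $T_K$ for a complex curve $T$. In this case the points of $T(\C)\seq T(K)$ are also called \textbf{constant}.

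We use the following consequences of the Riemann--Hurwitz formula without comment. A $d$-cover has at most $4d$ branch points. Given finitely many covers of a curve, a tuple of $K$-points above a non-branch point is a smooth point of the fiber product. The component through this point is geometrically irreducible, and its degree and genus are bounded in terms of the number of covers and their degrees and genera. Finite generation of fundamental groups gives the next fact.

\begin{fact}\label{fact:pi1}
Over $\overline{K}$, the number of covers of degree at most $d$ of a curve of genus $\gamma$, which are unramified outside a given set of $r$ points, is bounded in terms of $d$, $\gamma$, and $r$.
\end{fact}

\subsection{Intersection theory}

A \textbf{model} of a curve $C$ is a normal projective complex surface $Y$, fibered over $\Gamma$ with generic fiber $C$. We identify points of $C(K)$ with sections of $Y$. We write $F$ for the class of a fiber and $\omega_Y$ for the canonical class.

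On singular models we use Mumford's $\Q$-valued intersection pairing (see \cite{Sak}). Distinct prime divisors meet in a sum of nonnegative local contributions, and the projection and Hurwitz formulas hold for finite morphisms. We also need the following.

\begin{fact}\label{fact:Hodge}
Let $Y$ be a model.
\begin{enumerate}[$(a)$]
\item \textnormal{(Hodge index theorem)} The pairing is negative semidefinite on $F^\perp$. So if $D\cdot F=E\cdot F=0$ then $(D\cdot E)^2\leq D^2E^2$.
\item \textnormal{(adjunction)} If $R$ is a prime divisor then $(\omega_Y+R)\cdot R\geq -2$. If $Y$ is smooth and $z$ is a section then $\omega_Y\cdot z+z^2=2g-2$.
\end{enumerate}
\end{fact}

\begin{fact}[Langer \cite{Lan}]\label{fact:Langer}
Let $Y$ be a smooth model, let $z_1,\ldots,z_n$ be distinct sections, and fix a rational number $0<a\leq 1$. Set $\Delta=a\sum_i z_i$, and let $s(P)$ be the number of these sections through a point $P$. If $(\omega_Y+\Delta)\cdot F>0$ and $as(P)\leq 1$ for all $P$, then
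\[
(\omega_Y+\Delta)^2\leq 3|c_2(Y)|+6ang+\tfrac34\sum_{s(P)\geq 2}a^2s(P)^2.
\]
\end{fact}
\begin{proof}
We may assume $(\omega_Y+\Delta)^2>0$, and so $\omega_Y+\Delta$ is big. The pair $(Y,\Delta)$ is log canonical since $\Delta$ has multiplicity at most $1$ everywhere. For a log canonical pair $(Y,\sum a_iD_i)$ on a smooth projective surface, with some multiple of $\omega_Y+\sum a_iD_i$ effective, \cite[Theorem 0.1 and Corollary 0.2]{Lan} give
\[
\Big(\omega_Y+\sum a_iD_i\Big)^2\leq 3\Big(c_2(Y)+\sum a_i(2g_i-2)+\sum_P\big(r_P-m_P+m_P^2/4\big)\Big).
\]
Here $g_i$ is the geometric genus of $D_i$, the last sum is over the singular points of $\bigcup D_i$, and $r_P$ and $m_P$ are the weighted number of branches and the weighted multiplicity at $P$. In our case $r_P=m_P=as(P)$.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $Y$ be a smooth model of a curve $C$ of genus $\gamma$, with $n\geq b_2(Y)+2\gamma+3$ pairwise disjoint sections. Then at least $n-b_2(Y)$ of them are fibers of a morphism $Y\to T$ to a complex curve, such that $Y\to T\times\Gamma$ is birational. In particular, $C$ and these points are constant.
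\end{lemma}
\begin{proof}
At most $b_2(Y)$ of the sections have negative self-intersection. By the Hodge index theorem, the others have self-intersection $0$ and are numerically equivalent. By \cite[Theorem 2.1]{Tot}, three or more pairwise disjoint connected curves with proportional classes are rational multiples of fibers of a fibration $Y\to T$. If the induced map $C\to T_K$ has degree $\mu$, then it has ramification index $\mu$ at each of these sections. There are more than $2\gamma+2$ of them, so $\mu=1$ by Riemann--Hurwitz.
\end{proof}

\subsection{Discs}

Let $z$ be a section of a smooth model $Y$, and fix $v\in\Gamma$. Choose local coordinates $(t,y)$ at $z(v)$, with $t$ a parameter at $v$ and $z=\{y=0\}$. The \textbf{disc} of \textbf{depth} $r\geq 1$ on $z$ over $v$ is the infinitely near point of $z$ obtained after $r-1$ blow-ups, i.e., the origin of the coordinates $(t,y/t^{r-1})$. So a disc of depth $1$ is a point of $Y$.

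Given a curve $B\seq Y$, let $m_P(B)$ be the multiplicity of its strict transform at a disc $P$. We say $P$ \textbf{lies on} $B$ if $m_P(B)>0$. If $B$ has no vertical component then $m_P(B)\leq B\cdot F$. By Noether's formula, if $z\not\seq B$ then
\[
z\cdot B=\sum_{P\text{ on }z}m_P(B).
\]
Moreover, at most $B\cdot B'$ discs lie on both of two distinct irreducible curves $B,B'$.

\section{Heights of covers}\label{sec:heights}

Let $S=\P^1\times\Gamma$, and let $\sigma$ be the class of a constant section. The \textbf{height} $h(x)$ of $x\in\P^1(K)$ is its degree as a map $\Gamma\to\P^1$. Numerically, $x=\sigma+h(x)F$ and $\omega_S=-2\sigma+(2g-2)F$. Note that every curve in $S$ is nef. The \textbf{height} $h(\pi)$ of a $d$-cover is $B\cdot\sigma$, where $B\seq S$ is the closure of the branch locus of $\pi$.

\begin{lemma}\label{lem:model}
Let $\pi\colon C\to\P^1$ be a $d$-cover, and fix $H\geq 1$. Suppose $h(\pi)\leq H$, and $\pi$ has a value of height at most $H$ which is not a branch point.
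\begin{enumerate}[$(a)$]
\item The normalization of $S$ in $K(C)$ is \'etale outside a reduced curve $B_\pi\seq S$, which consists of the closure of the branch locus and $O(H)$ fibers.
\item There is a smooth model $Y$ of $C$, and a morphism $\rho\colon Y\to S$ extending $\pi$, such that $b_2(Y)$, $c_2(Y)$, and $\omega_Y^2$ are $O(H)$, and the ramification divisor $R_\rho=\omega_Y-\rho^*\omega_S$ satisfies $0\leq R_\rho\leq 2\rho^*B_\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part $(a)$. Let $B$ be the closure of the branch locus, and let $x_0$ be the given value. By the degree of the discriminant, $B+x_0$ is \'etale over $\Gamma$ outside $O(H)$ places. Let $U$ be a small punctured neighborhood of any other place. The fundamental group of $(\P^1\times U)\backslash B$ is the product of that of a fiber with the cyclic group generated by a loop along $x_0$. The monodromy of this loop commutes with a transitive group, and fixes the sheet given by a $K$-point above $x_0$. So it is trivial, and the cover is unramified along the central fiber.

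Part $(b)$. The curve $B_\pi$ has $O(H)$ components, arithmetic genus $O(H)$, and multiplicity $O(1)$ at every point. So $O(H)$ blow-ups, each centered on its strict transform, produce a surface $S'$ on which its reduced total transform $D$ has simple normal crossings. By induction on the blow-ups, the relative canonical divisor of $S'\to S$ is at most the pullback of $B_\pi$. The normalization of $S'$ in $K(C)$ is singular only above the $O(H)$ nodes of $D$, where it has cyclic quotient singularities of bounded order \cite[III.5]{BHPV}. Let $Y$ be its minimal resolution. The map $Y\to S'$ is toroidal, so its ramification divisor is at most the pullback of $D$. This gives the bound on $R_\rho$. Stratifying by $D$ shows $c_2(Y)=O(H)$. Since $b_1(Y)\leq 2g+2d$, we have $b_2(Y)=O(H)$, and then $\omega_Y^2=O(H)$ by the signature formula.
\end{proof}

In the setting of the lemma, suppose $z,z'\in C(K)$ lie above distinct non-branch points $x,x'$ of height $O(H)$. The projection formula and adjunction give
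\begin{equation}\label{eq:sections}
\omega_Y\cdot z=O(H),\qquad z^2=O(H),\qquad 0\leq z\cdot z'\leq h(x)+h(x').
\end{equation}

\begin{lemma}\label{lem:coverheight}
There is $q_0=O(1)$ such that if a $d$-cover $\pi$ has $q_0$ values of height at most $a$, then $h(\pi)=O(a+1)$.
\end{lemma}
\begin{proof}
Let $x_1,\ldots,x_q$ be distinct non-branch values of height at most $a$, with lifts $z_1,\ldots,z_q$. Here $q\geq 3$ will be chosen at the end, and implied constants do not depend on it. Let $H=\max\{h(\pi),a,1\}$, take $Y$ from Lemma \ref{lem:model}, and let $\delta=\deg\pi$. Set $\alpha=\frac1q\sum x_i$ and $\zeta=\frac1q\sum z_i$, and define
\[
D=\zeta-\tfrac1\delta\rho^*\alpha,\qquad E=\omega_Y-\tfrac1\delta\rho^*\rho_*\omega_Y.
\]
Both classes are in $F^\perp$. By \eqref{eq:sections}, $-D^2=\alpha^2/\delta-\zeta^2=O(a+H/q)$. Also $E^2=\omega_Y^2-(\rho_*\omega_Y)^2/\delta=O(H)$. The divisor $\rho_*R_\rho$ contains the closure of the branch locus, and so $\alpha\cdot\rho_*\omega_Y\geq h(\pi)-O(a+1)$. Since $D\cdot E=\omega_Y\cdot\zeta-\frac1\delta\alpha\cdot\rho_*\omega_Y$, the Hodge index theorem yields
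\[
h(\pi)\leq\delta\,\omega_Y\cdot\zeta+O\big(a+1+\sqrt{Ha}+H/\sqrt q\big).
\]

Now blow up the $O(q^2a)$ discs lying on two of the $z_i$. This makes the sections disjoint, and does not decrease their canonical degrees. Fact \ref{fact:Langer}, with coefficient $1$, then gives $q\,\omega_Y\cdot\zeta\leq O(H+q^2a+q)$. Altogether,
\[
h(\pi)=O\big(H/\sqrt q+\sqrt{Ha}+q(a+1)\big).
\]
For large $q$, this implies $h(\pi)=O(a+1)$. Take $q_0=q+4d$.
\end{proof}

The next lemma is a form of the height inequality for function fields (cf.\ Vojta \cite{Voj}). We include the proof to make the dependence on $H$ clear.

\begin{lemma}\label{lem:pointheight}
In the setting of Lemma \ref{lem:model}, if $C$ has genus $\gamma\geq 2$ then every value of $\pi$ has height $O(H)$.
\end{lemma}
\begin{proof}
Fix $z\in C(K)$, and let $x=\pi(z)$, $h=h(x)$, and $\delta=\deg\pi$. Fact \ref{fact:Langer}, applied to $\Delta=z$, gives $\omega_Y\cdot z\leq O(H)$. The classes $D=z-\frac1\delta\rho^*x$ and $E=\omega_Y-\frac{2\gamma-2}{\delta}\rho^*\sigma$ are in $F^\perp$. We have $\omega_Y\cdot\rho^*\sigma=O(H)$, and so $E^2=O(H)$. By adjunction, $-D^2=2h/\delta-z^2\leq O(h+H)$. Finally,
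\[
\tfrac{2\gamma-2}{\delta}h=\omega_Y\cdot z-\tfrac1\delta\,\omega_Y\cdot\rho^*\sigma-D\cdot E\leq O\big(H+\sqrt{H(h+H)}\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:constant}
There is $q_1=O(1)$ with the following property. Let $\pi\colon C\to\P^1$ and $f\colon T_K\to\P^1$ be $d$-covers, where $T$ is a complex curve. If $q_1$ points of $f(T(\C))$ are values of $\pi$, then there is a nonconstant map of complex curves $T'\to T$ such that $T'_K\to T_K\to\P^1$ factors through $\pi$. In particular, every point of $f(T(\C))$ is a value of $\pi$.
\end{lemma}
\begin{proof}
Some component of $T_K\times_{\P^1}C$ has many smooth $K$-points lying above distinct constant points of $T_K$. Let $C'$ be its normalization. Choose a nonconstant $u\in\C(T)$ of degree at most $d+1$. Then $u\colon C'\to\P^1$ is an $O(1)$-cover with many constant values. By Lemma \ref{lem:coverheight} it has height $O(1)$, so Lemma \ref{lem:model} gives a model $Y$ with $b_2(Y)=O(1)$. Lifts of distinct constants are disjoint in $Y$.

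By Lemma \ref{lem:disjoint}, $C'=T'_K$, and $u\colon Y\to\P^1$ contracts a fiber of $Y\to T'$. It then contracts every fiber, and so $u\in\C(T')$. Since $\C(T)$ is algebraic over $\C(u)$, and $\C(T')$ is algebraically closed in $K(T')$, we have $\C(T)\seq\C(T')$.
\end{proof}

\section{Crossings}\label{sec:cross}

In this section, $C$ is a curve of genus $\gamma$ with $2\leq\gamma\leq d$, and $Z\seq C(K)$ is a large finite set.

\subsection{Adapted coordinates}

Let $q=(2d+1)q_0$, where $q_0$ is given by Lemma \ref{lem:coverheight} for $d(2d+1)$-covers. We may assume $q_0>4d(2d+1)$.

\begin{definition}\label{def:adapted}
Let $H\geq 1$ be the least integer for which some nonconstant $x\in K(C)$, of degree at most $2\gamma+1$, takes values of height less than $H$ at $q$ points of $Z$. We call such a pair $(x,H)$ \textbf{adapted to $Z$}.
\end{definition}

Fix an adapted pair. Suppose $\pi\colon C'\to C$ is a cover, with degree and genus at most $d$, such that $Z\seq\pi(C'(K))$. By Lemma \ref{lem:coverheight}, the hypotheses of Lemma \ref{lem:model} hold for $x\circ\pi$, with $O(H)$ in place of $H$. In particular, they hold for $x$ itself. We let $\rho\colon Y\to S$ be the resulting model of $C$. By Lemma \ref{lem:pointheight}, all values of $x$ have height $O(H)$.

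Call $Z'\seq Z$ \textbf{separated} if $x$ is injective on $Z'$ and $x(Z')$ contains no branch point of $x$. Then \eqref{eq:sections} applies to the points of $Z'$. There is a separated set of size at least $|Z|/(2d+1)-O(1)$.

The minimality of $H$ is used only in the next lemma.

\begin{lemma}\label{lem:RR}
There is $c_1>0$, depending only on $d$ and $g$, such that the following holds if $H$ is large. On any smooth model of $C$, each $z\in Z$ satisfies either $z^2<-c_1H$, or $z\cdot z'>c_1H$ for all but $O(1)$ points $z'\in Z$.
\end{lemma}
\begin{proof}
Suppose $z^2\geq -h$, and $z\cdot z'\leq h$ for $q+2\gamma+1$ other points $z'\in Z$, where $h\geq 0$. Let $L=(2\gamma+1)z+kF$. The class $\omega-L$ has negative degree on $F$, so $h^2(L)=0$. We also have $\chi(\cO)\geq(\gamma-1)(g-1)$ by \cite[III.18]{BHPV}. So Riemann--Roch gives
\[
h^0(L)\geq(\gamma+2)k-O(h+1).
\]
Suppose all sections of $L$ are proportional over $K$. They have at most $2\gamma+1$ zeros on $C$, so restriction to one of the $z'$ is injective. Hence $h^0(L)\leq L\cdot z'+1\leq k+O(h+1)$. Therefore, for a suitable $k=O(h+1)$, two sections of $L$ have a nonconstant ratio $x'\in K(C)$. This function has degree at most $2\gamma+1$. At any of the points $z'$ which is not a common zero of the two sections, its value has height at most $L\cdot z'=O(h+1)$. There are at least $q$ such points, so $H=O(h+1)$.
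\end{proof}

\subsection{Heavy and light discs}

Let $Z'=\{z_1,\ldots,z_n\}$ be separated. Given a disc $P$ of $Y$, let $s(P)$ be the number of $z_i$ on which it lies. Fix $1\leq\tau<n$. Call $P$ \textbf{heavy} if $s(P)/n>1/\tau$, and \textbf{light} otherwise. Let $A(\tau)$ be the number of heavy discs, and let $Y_\tau$ be the model obtained by blowing them all up. Set $\zeta=\frac1n\sum z_i$. On $Y_\tau$ we have
\[
\Lambda(\tau):=\frac1{n^2}\sum_{i\neq k}z_i\cdot z_k=\frac{1}{n^2}\sum_{P\text{ light}}s(P)(s(P)-1).
\]
By \eqref{eq:sections}, the sum of $(s(P)/n)^2$ over all discs with $s(P)\geq 2$ is $O(H)$. So
\begin{equation}\label{eq:A}
A(\tau)=O(\tau^2H)\quad\text{and}\quad\int_1^nA(\tau)\,\frac{d\tau}{\tau^3}=O(H).
\end{equation}
It follows that $\zeta^2=\Lambda(\tau)+O(\tau^2H/n)$ on $Y_\tau$.

\begin{definition}
A \textbf{crossing} of $Z'$ is a pair $(v,I)$, where $v\in\Gamma$, $2\leq|I|\leq 6$, and $I$ is the set of all members of $Z'$ through some disc over $v$. We write $\crs(Z')$ for the number of crossings.
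\end{definition}

Crossings are counted without multiplicity. The next result says that they nevertheless account for a positive proportion of all intersections.

\begin{proposition}\label{prop:cross}
There are $c>0$ and $n_0$, depending only on $d$ and $g$, such that if $|Z|$ is large in terms of $d$, $g$, and $n$, then one of the following holds.
\begin{enumerate}[$(i)$]
\item The curve $C$ is constant, and $Z$ contains $n$ constant points.
\item There is a separated set of size $n$, in which every subset $Z'$ of size at least $n_0$ satisfies $\crs(Z')\geq c|Z'|^2H$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Case 1: $H$ is large.} We show that any separated set $Z'$, of large size $n$, satisfies $\crs(Z')\geq cn^2H$. Suppose not. Define
\[
J(\tau)=\omega_Y\cdot\zeta+\sum_{P\text{ heavy}}\Big(\frac{s(P)}{n}-\frac1\tau\Big).
\]
Then $J$ is continuous, $J\geq -O(H)$, and $J'(\tau)=A(\tau)/\tau^2$ outside a finite set. Also $\omega_{Y_\tau}\cdot\zeta=J+A/\tau$.

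For rational $\tau\geq 3$, apply Fact \ref{fact:Langer} to $\Delta=\tau\zeta$ on $Y_\tau$. The left side is
\[
\omega_Y^2+A+2\tau J+\tau^2\Lambda+O(\tau^4H/n).
\]
We have $\frac34s^2\leq\frac78s(s-1)$ for $s\geq 7$, and $\frac34s^2\leq 27$ for $s\leq 6$. So the right side is at most
\[
3|c_2(Y)|+3A+6\tau g+\tfrac78\tau^2\Lambda+27\tau^2\crs(Z')/n^2.
\]
Therefore there is $C_1=O(1)$ such that, for any fixed $\tau_{\max}$,
\begin{equation}\label{eq:main}
\tau J(\tau)-A(\tau)+\tfrac1{16}\tau^2\Lambda(\tau)\leq C_1H\qquad(3\leq\tau\leq\tau_{\max}),
\end{equation}
provided $H$, $n$, and $1/c$ are large in terms of $\tau_{\max}$. By continuity this holds for real $\tau$ outside a finite set. We reach a contradiction for a suitable $\tau_{\max}=O(1)$.

Fix a small $\epsilon>0$. By \eqref{eq:A}, there is $\tau_1\geq 1/\epsilon$, bounded in terms of $\epsilon$, such that $A(\tau_1)\leq\epsilon\tau_1^2H$. Then \eqref{eq:main} gives $\Lambda(\tau_1)=O(\epsilon H)$. So, on $Y_{\tau_1}$, the second alternative in Lemma \ref{lem:RR} holds for only $O(\epsilon n)$ of the $z_i$. These satisfy $z_i^2\leq O(H)$, and the others satisfy $z_i^2<-c_1H$. Choosing $\epsilon$ small enough, adjunction gives
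\[
\omega_{Y_{\tau_1}}\cdot\zeta\geq c_1H/2.
\]
For $\tau\geq\tau_1$, we have $J(\tau)\geq\omega_{Y_{\tau_1}}\cdot\zeta-A(\tau_1)/\tau$. So there is $\tau_2=O(1)$ such that $\tau_2\geq\max\{3,4C_1/c_1\}$ and $J(\tau_2)\geq c_1H/4$.

By \eqref{eq:main}, $(J/\tau)'=(A-\tau J)/\tau^3\geq -C_1H/\tau^3$. Integrating, we get $J(\tau)/\tau\geq c_1H/(8\tau_2)$ on $[\tau_2,\tau_{\max}]$. Using \eqref{eq:main} once more,
\[
\int_{\tau_2}^{\tau_{\max}}A(\tau)\,\frac{d\tau}{\tau^3}\geq\frac{c_1H}{8\tau_2}\log\frac{\tau_{\max}}{\tau_2}-C_1H.
\]
For large $\tau_{\max}$, this contradicts \eqref{eq:A}.

\medskip
\emph{Case 2: $H=O(1)$.} Any two members of a separated set share at most $b=O(1)$ discs. By Ramsey's theorem, we can find a separated set $Z'$, as large as we like, such that for $2\leq k\leq b+3$, any $k$ members share the same number $N_k$ of discs. Then $N_k=N_{k+1}$ for some $k\leq b+2$. So a disc lying on $k$ members of $Z'$ lies on all of them. Let $\Omega$ be the set of discs lying on all members.

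If $N_3>|\Omega|$, then every triple shares a disc outside $\Omega$. So every pair shares at least $(|Z'|-2)/k>b$ discs, which is impossible. Hence each disc outside $\Omega$ lies on at most two members. If $N_2>|\Omega|$, then every pair gives a crossing, in any subset of size at least $3$, and $(ii)$ holds. Otherwise, the sections become disjoint after blowing up $\Omega$. The resulting surface has $b_2=O(1)$, so $(i)$ holds by Lemma \ref{lem:disjoint}.
\end{proof}

\subsection{Differential equations}

Let $t\in K$ be nonconstant of degree at most $2g+1$, and let $\partial=d/dt$. Note that $h(\partial x)\leq 2h(x)+O(1)$ for $x\in K$.

\begin{proposition}\label{prop:ODE}
Let $u,w\in K(C)$ have degree at most $d$, with $u$ nonconstant. Suppose $\partial(u(z))=w(z)$ for all $z\in Z$. If $|Z|$ is large in terms of $d$, $g$, and $n$, then $C$ is constant and $Z$ contains $n$ constant points.
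\end{proposition}
\begin{proof}
Let $(x,H)$ be adapted to $Z$. Differentiating the minimal polynomial relation between $u$ and $x$, we find $p\in K(C)$ of degree $O(1)$ such that $\partial(x(z))=p(z)$ for all but $O(1)$ points $z\in Z$. Let $G\in K[X,X']$ be irreducible with $G(x,p)=0$. Then $G$ has degree $O(1)$. Let $G_0(X)$ be its leading coefficient in $X'$, and let $G_1$ be its partial derivative with respect to $X'$. The function $G_0(x)G_1(x,p)$ on $C$ is nonzero.

Suppose the conclusion fails. By Proposition \ref{prop:cross}, there is a separated set $Z'=\{z_1,\ldots,z_k\}$, as large as we like, with $\crs(Z')\geq ck^2H$. Write $x_i=x(z_i)$. We may assume that each $x_i$ is finite, $\partial x_i=p(z_i)$, and $G_0(x_i)G_1(x_i,\partial x_i)\neq 0$. By B\'ezout's theorem, $G$ is determined up to a scalar by vanishing at $O(1)$ of the points $(x_i,\partial x_i)$. So, by Cramer's rule, we may assume its coefficients have height $O(H)$.

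Fix $i$. For all but $O(H)$ places $v$, the function $t-t(v)$ is a local parameter, $x_i$ and the coefficients of $G$ are regular, and $G_0(x_i)$ and $G_1(x_i,\partial x_i)$ are units. Suppose $z_j(v)=z_i(v)$ for such a place. At this point of $Y$, the function $p$ is integral over the local ring, and hence regular. So $(x_j,\partial x_j)$ and $(x_i,\partial x_i)$ agree at $v$. By the implicit function theorem, $x_i$ and $x_j$ solve the same regular initial value problem, and so $j=i$.

Thus each $z_i$ meets the other sections over only $O(H)$ places. Over a given place it belongs to at most five crossings, since these are nested. So $\crs(Z')=O(kH)$, which is a contradiction for large $k$.
\end{proof}

\section{Common values}\label{sec:common}

We call covers of a curve \textbf{independent} if their fiber product is geometrically irreducible. Independent covers of degree at least $2$ are pairwise non-isomorphic over $\overline K$. So, by Fact \ref{fact:pi1}, only boundedly many of them (of bounded degree) are unramified outside a given finite set.

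\begin{proposition}\label{prop:core}
There is $M=O(1)$ with the following property. Let $C$ have genus between $2$ and $d$, and let $\pi_j\colon C_j\to C$, for $1\leq j\leq M$, be independent covers of degree between $2$ and $d$ and genus at most $d$. Suppose $Z\seq\bigcap_j\pi_j(C_j(K))$ is finite, and large in terms of $d$, $g$, and $k$. Then there is a cover $T_K\to C$ by a constant curve, of degree and genus $O(1)$, such that $k$ points of $Z$ are images of constant points.
\end{proposition}
\begin{proof}
We will choose a large integer $m$, set $\tau=m^3$, choose $M'$ large in terms of $\tau$, and then choose $M$ large in terms of $M'$. Finally, $n$ will be large in terms of all of these and $k$. Implied constants without subscripts, and the constants $c,c_2,c_3>0$ below, do not depend on these choices.

Let $(x,H)$ be adapted to $Z$, with model $\rho\colon Y\to S$. By Fact \ref{fact:pi1}, after renumbering we can choose a branch point $b_j\in C(\overline K)$ of $\pi_j$, for each $j\leq M'$, such that the points $e_j=x(b_j)$ are pairwise non-conjugate over $K$ and are not branch points of $x$. We discard the remaining covers. If Proposition \ref{prop:cross}$(i)$ holds then we are done. So we may fix a separated set $Z'=\{z_1,\ldots,z_n\}$ with $\crs(Z')\geq cn^2H$, such that no $x_i=x(z_i)$ is a branch point of any $x\circ\pi_j$. Choose lifts $z_{ij}\in C_j(K)$.

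Let $B_j\seq Y$ be the closure of $b_j$, and let $\Delta_j=\rho^*B_{x\circ\pi_j}$, as in Lemma \ref{lem:model}. Then $B_j$ has multiplicity $1$ in $\Delta_j$, and $B_j\cdot F=O(1)$. By the projection formula and Lemma \ref{lem:model}$(b)$, the numbers
\[
z_i\cdot\Delta_j,\qquad B_j\cdot\Delta_j,\qquad B_j\cdot B_l\ \ (l\neq j),\qquad\omega_Y\cdot B_j
\]
are $O(H)$. We have $-2-\omega_Y\cdot B_j\leq B_j^2\leq B_j\cdot\Delta_j$, and so $B_j^2=O(H)$ as well. Call a point of $B_j$ \textbf{bad} if it is a singular point of $B_j$, or lies on another component of $\Delta_j$. By these bounds, $B_j$ has $O(H)$ bad points.

\medskip
\emph{Step 1: The lifts meet the ramification curves.} In this step we work on $Y_\tau$, and write $z_i$ and $B_j$ for strict transforms. By \eqref{eq:A}, the intersection numbers above are now $O_\tau(H)$. Each crossing gives a light disc, so $\Lambda(\tau)\geq 2cH$. Hence $cH\leq\zeta^2\leq O(H)$.

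We first claim that $\zeta\cdot B_j\geq cH/4$ for all but $O_\tau(1)$ indices $j$. Let $I$ be the set of exceptions, and let $\beta$ be the average of $B_j/(B_j\cdot F)$ over $I$. Then $\zeta\cdot\beta<cH/4$ and $\beta^2\geq -O_\tau(H/|I|)$. Since $(\zeta-\beta)^2\leq 0$, we get $|I|=O_\tau(1)$.

Let $\pi_j\colon W_j\to Y_\tau$ be the normalization in $K(C_j)$, of degree $\delta_j$. Its branch locus is contained in the preimage of $\Delta_j$. Set
\[
\zeta_j=\tfrac1n\textstyle\sum_iz_{ij},\qquad D_j=\zeta_j-\tfrac1{\delta_j}\pi_j^*\zeta.
\]
Then $\pi_{j*}D_j=0$, and so $D_j\in F^\perp$. We claim that
\begin{equation}\label{eq:Bessel}
\textstyle\sum_j(-D_j^2)=O(H).
\end{equation}
Let $\pi\colon W\to Y_\tau$ be the normalization in the compositum of the $K(C_j)$, which has degree $\delta=\prod_j\delta_j$, and let $p_j\colon W\to W_j$ be the projections. The tuples $(z_{ij})_j$ give $n$ sections of $W$. Let $\zeta_W$ be their average. The ramification divisor of $\pi$ is at most the pullback of $\sum_j\Delta_j$. So, by adjunction, each of these sections has self-intersection at least $-O_{\tau,M'}(H)$. Hence $\zeta_W^2\geq -O_{\tau,M'}(H/n)$.

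For $l\neq j$, independence implies that $p_{l*}p_j^*D_j$ is a multiple of $\pi_l^*\pi_{j*}D_j=0$. So the classes $p_j^*D_j$ are pairwise orthogonal. If $D=\zeta_W-\frac1\delta\pi^*\zeta$, then
\[
D\cdot p_j^*D_j=D_j^2,\qquad (p_j^*D_j)^2=\frac{\delta}{\delta_j}D_j^2,\qquad -D^2=\frac{\zeta^2}{\delta}-\zeta_W^2.
\]
Bessel's inequality in $F^\perp$ now gives $\sum_j\delta_j(-D_j^2)\leq\zeta^2-\delta\zeta_W^2$. For large $n$, this proves \eqref{eq:Bessel}.

Next, choose a prime divisor $R=R_j$ of $W_j$ above $B_j$ with ramification index $e\geq 2$, and write $\pi_{j*}R=fB_j$. We bound $R^2$ from below. By adjunction and the Hurwitz formula,
\[
eR^2\geq -2-f\,\omega_{Y_\tau}\cdot B_j-\sum_{R'\neq R}(e'-1)R'\cdot R,
\]
where $e'$ is the ramification index of the prime divisor $R'$. The $R'$ that do not lie above $B_j$ contribute $O_\tau(H)$ to the sum, by the projection formula. Those above $B_j$ contribute at most $(1-\frac1d)(fB_j^2-eR^2)$, because $e'-1\leq(1-\frac1d)e'$ and $\pi_j^*B_j\cdot R=fB_j^2$. Rearranging gives $R^2\geq -O_\tau(H)$.

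So $E_j=R_j-\frac f{\delta_j}\pi_j^*B_j$ is in $F^\perp$ and satisfies $-E_j^2=O_\tau(H)$. Moreover,
\[
R_j\cdot\zeta_j=\tfrac f{\delta_j}\,B_j\cdot\zeta+D_j\cdot E_j.
\]
By \eqref{eq:Bessel} and the Hodge index theorem, $|D_j\cdot E_j|\leq cH/(8d)$ for all but $O_\tau(1)$ indices $j$. Since $M'$ is large, we may renumber so that
\begin{equation}\label{eq:ram}
R_j\cdot\zeta_j\geq c_2H\qquad(1\leq j\leq m),
\end{equation}
where $c_2=c/(8d)$. From now on, $j$ ranges over $1,\ldots,m$.

\medskip
\emph{Step 2: The sections are often tangent to the branch curves.} Let $r_{ij}(v)$ be the number of discs of $Y$ over $v$ lying on both $z_i$ and $B_j$. Define
\[
\Theta_i=\sum_{v\in\Gamma}\max\{0,\,r_{i1}(v)-1,\,\ldots,\,r_{im}(v)-1\}.
\]
Note that $\Theta_i=O(mH)$. Let $N_{ij}$ be the number of light discs of depth at least $2$ lying on both $z_i$ and $B_j$. Let $N'_{ij}$ be the number of light bad points of $B_j$ lying on $z_i$. We claim that
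\begin{equation}\label{eq:local}
R_j\cdot z_{ij}=O(N_{ij}+N'_{ij}).
\end{equation}

Suppose $R_j$ meets $z_{ij}$ over $v$. Their local intersection number is at most that of $B_j$ and $z_i$ on $Y_\tau$. By Noether's formula, this is $O(1)$ times the number of light discs over $v$ lying on both. All of these discs are counted by $N_{ij}+N'_{ij}$, except possibly the point $P=z_i(v)$ itself, in the case that it is light and not bad. In this case, $Y_\tau=Y$ near $P$, and the branch locus near $P$ is the smooth curve $B_j$. So near $z_{ij}(v)$, a local equation of $B_j$ pulls back to the $e$-th power of a local equation of $R_j$. Since $e\geq 2$, the section $z_i$ is tangent to $B_j$ at $P$. So some disc over $v$ is counted by $N_{ij}$, and \eqref{eq:local} follows.

Now average over $i$. A light disc lies on at most $n/\tau$ of the sections, so the average of $N'_{ij}$ is $O(H/\tau)$. The sum $\sum_jN_{ij}$ is at most $\Theta_i$, plus $m$ times the number of light discs on $z_i$ that lie on two of the $B_j$. In total, $O(m^2H)$ discs lie on two of the $B_j$. So this second term has average $O(m^3H/\tau)=O(H)$. By \eqref{eq:ram} and \eqref{eq:local}, if $m$ is large then
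\begin{equation}\label{eq:tangent}
\frac1n\sum_i\Theta_i\geq c_3mH
\end{equation}
for some $c_3>0$.

\medskip
\emph{Step 3: An auxiliary polynomial.} Let $\Sigma\seq\Gamma$ be the finite set of places over which some $z_i$ meets some $B_j$. After composing $x$ with a general complex M\"obius transformation, we may assume that each $e_j$ is finite and each $x_i$ is regular on $\Sigma$. Choose $t\in K$ of degree $2g+1$ which is regular and unramified on $\Sigma$, and let $\partial=d/dt$. Fix a place $v_0\not\in\Sigma$.

The field $K(e_j)$ is the function field of the normalization $\Gamma_j$ of $\rho(B_j)$, which has genus $O(H)$ and degree $O(1)$ over $\Gamma$. The function $e_j$ has degree $O(H)$ on $\Gamma_j$, and hence so does $\partial e_j$.

Consider polynomials $G\in K[X,X']$ of total degree at most $L$, with coefficients in $H^0(\Gamma,\cO(LHv_0))$. They form a complex vector space of dimension at least $\frac12L^2(LH-g)$. The poles of $G(e_j,\partial e_j)$ on $\Gamma_j$ are bounded by a fixed divisor of degree $O(LH)$, so its vanishing imposes $O(LH)$ linear conditions. Therefore, for some $L=O(\sqrt m)$, there is such a polynomial $G\neq 0$ with
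\[
G(e_j,\partial e_j)=0\qquad(1\leq j\leq m).
\]

Suppose $r=r_{ij}(v)\geq 2$. In local coordinates $(t,y)$ with $z_i=\{y=0\}$, some branch of $B_j$ is given by a Puiseux series $y(t)$ of order greater than $r-1$. Since $x$ is regular at $z_i(v)$, this gives a Puiseux expansion $\tilde e$ of $e_j$ such that
\[
\operatorname{ord}(x_i-\tilde e)>r-1\quad\text{and}\quad\operatorname{ord}(\partial x_i-\partial\tilde e)>r-2\geq 0.
\]
The coefficients of $G$ are regular at $v$, so $G(x_i,\partial x_i)$ has order greater than $r-2$ at $v$. Since it belongs to $K$, its order is at least $r-1$. But $G(x_i,\partial x_i)$ has height $O(LH)$. We conclude that
\[
G(x_i,\partial x_i)=0\quad\text{or}\quad\Theta_i=O(\sqrt m\,H).
\]

Choose $m$ large. By \eqref{eq:tangent} and the bound $\Theta_i=O(mH)$, the first alternative holds for a positive proportion of the indices $i$. So many of the points $(z_i,\partial x_i)$ are smooth points of a single component of the curve $G(x(z),p)=0$ in $C\times\mathbb A^1$, and this component dominates $C$. Its smooth projective model $C'$ is a cover of $C$ of degree and genus $O(1)$, because $m=O(1)$. Now apply Proposition \ref{prop:ODE} to $C'$, with $u=x$ and $w=p$.
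\end{proof}

It remains to extract independent covers from an arbitrary family.

\begin{theorem}\label{thm:family}
There are $m_0,d_0=O(1)$ with the following property. Let $X$ be a set of common values of $m_0$ pairwise non-isomorphic $d$-covers, and suppose $|X|$ is large in terms of $d$, $g$, and $k$. Then there is a complex curve $T$, and a $d_0$-cover $f\colon T_K\to\P^1$, such that $f(T(\C))$ contains $k$ points of $X$.
\end{theorem}
\begin{proof}
Discard the branch points, and choose lifts of the remaining points of $X$ to every cover. After shrinking $X$ by a bounded factor, we may assume that all of the resulting tuples lie on one component of the fiber product. Its function field is regular over $K$, and contains the function fields $L_1,\ldots,L_{m_0}$ of the covers as distinct subfields. Given a set $A$ of indices, let $L_A$ be the compositum of $K(\P^1)$ and the $L_j$ for $j\in A$. The points of $X$ lift compatibly to the curves of all of these fields.

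Let $\mu$ be an increasing function, to be specified. We claim that if $m_0$ is large in terms of $\mu$ and $d$, then there is a set $A$, of size bounded in terms of $\mu$ and $d$, such that $\mu(|A|)$ of the fields $L_AL_j$ are linearly disjoint proper extensions of $L_A$.

Start with $A=\emptyset$ and $e=d$. Suppose $[L_AL_j:L_A]\leq e$ for all $j$, where $e\geq 2$. Choose a maximal set $I$ such that $[L_{A\cup I}:L_A]=e^{|I|}$. If $|I|\geq\mu(|A|)$ then we are done. Otherwise, by maximality, we can replace $A$ by $A\cup I$ and $e$ by $e-1$. If we reach $e=1$, then all of the $L_j$ lie in an extension of $K(\P^1)$ of bounded degree. Such an extension has boundedly many intermediate fields, so this cannot happen for large $m_0$. The claim follows.

By regularity, the resulting covers of the curve of $L_A$ are independent. Using Fact \ref{fact:pi1}, choose $2d+1$ of them, each branched at a point where the previous ones are not. Let $C$ be the curve of their compositum, and let $\delta$ be its degree over $L_A$. Each of the $2d+1$ points contributes at least $\delta/d$ to the ramification, so $C$ has genus at least $2$. The remaining covers pull back to independent covers of $C$, and all degrees and genera are bounded in terms of $d$ and $|A|$. So we can define $\mu$ in such a way that Proposition \ref{prop:core} applies. Take $f$ to be the composition $T_K\to C\to\P^1$.
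\end{proof}

\section{Stable formulas and sumsets}\label{sec:app}

Let $m_0$ and $d_0$ be as in Theorem \ref{thm:family}. Let $q_1$ be given by Lemma \ref{lem:constant} for $\max\{d,d_0\}$-covers.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Suppose $N$ is large and $(i)$ fails. Apply Theorem \ref{thm:family}, with $k=q_1$, to $m_0$ of the covers and the set of common values of all $N$ covers. We obtain $f\colon T_K\to\P^1$. For each $j\leq N$, Lemma \ref{lem:constant} gives a map of complex curves $T_j\to T$ whose composition with $f$ factors through $\pi_j$. A complex curve dominating all of the $T_j$ over $T$ witnesses $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We first show that the relation ``$x$ is a value of $\pi$'', between points and $d$-covers, is stable. Suppose $x_i$ is a value of $\pi_j$ exactly when $i\leq j$, for $i,j\leq N$. Then the points are distinct and the covers are pairwise non-isomorphic. The first $N-m_0$ points are common values of the last $m_0$ covers. So if $N$ is large, Theorem \ref{thm:family} gives a $d_0$-cover $f\colon T_K\to\P^1$, and indices $i_1<\ldots<i_{q_1+1}$, such that the corresponding points lie in $f(T(\C))$. The cover $\pi_{i_{q_1}}$ has the first $q_1$ of these points as values, but not the last. This contradicts Lemma \ref{lem:constant}.

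Now let $\theta$ be given. For each $y$, the formula $\theta(x,y,z)$ defines a constructible subset of the $(x,z)$-plane of bounded complexity. Consider its $K$-irreducible pieces. An open piece projects onto all but boundedly many $x\in K$. Points, vertical lines, and geometrically reducible curves contribute boundedly many $x$. Any other curve contributes the values of its normalization, up to a set of bounded size. So there is an integer $d$ such that every set $\varphi(K;y)$ differs, by at most $d$ points, from a union of at most $d$ value sets of $d$-covers. Thus $\varphi(x;y)$ is a Boolean combination of finitely many stable relations. By Ramsey's theorem, it is stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:EM}]
Part $(a)$. The covers $y_j^\ell=x+a_j$ are pairwise non-isomorphic, and their normalized fiber product $C$ is a curve of genus at least $2$ when $N$ is large. If they have $N$ common values then, by Theorem \ref{thm:uniform}, $C$ is dominated by a constant curve. A complex curve dominates only finitely many curves of genus at least $2$, by the theorem of de Franchis and Severi. So $C$ becomes constant over $\overline K$. Its automorphisms are then constant too, and hence so is its quotient map by the deck group $(\Z/\ell\Z)^N$. Therefore the branch points $\infty,-a_1,\ldots,-a_N$ have constant cross-ratios, i.e., $(a_j-a_1)/(a_2-a_1)\in\C$ for all $j$.

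Part $(b)$. By part $(a)$, any $N$ elements of $B$ lie on a complex line, and so $B\seq w+u\C$ for some $u\neq 0$. Choose distinct elements $w+uc_1,\ldots,w+uc_N$ of $B$. Fix $a\in A$, and suppose $x=(a+w)/u$ is not constant. Each $(x+c_j)/(x+c_1)$ is an $\ell$-th power in $K$. So $\Gamma$ dominates the complex curve obtained from $\P^1$ by adjoining these $\ell$-th roots. This curve has genus greater than $g$ when $N$ is large, which is a contradiction. Thus $A\seq -w+u\C$.
\end{proof}

\begin{remark}
The bound on the number of quantifiers in Theorem \ref{thm:stable} is optimal. Indeed, by \cite[Section 3]{CFTY}, the formula
\[
\exists v\,\exists w\,\big(((t+x)v^2-y)^2=(t^2-4)w^2+4\big)
\]
has the strict order property in $\C(t)$. The assumption on the characteristic is also necessary, by the argument of \cite[Section 2]{CFTY}. If $p$ is odd, $Q$ is a power of $p$, and $x\in\overline{\F}_p$, then $(t^Q-x)/(t-x)$ is a square in $\overline{\F}_p(t)$ exactly when $x\in\F_Q$. So a chain of finite fields witnesses instability.

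We do not know whether $x$ can be replaced by a tuple of variables. Our proof uses this restriction in an essential way, since it is what allows us to work on surfaces.
\end{remark}

\end{document}
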